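\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}{Problem}

\newcommand{\sd}{\operatorname{sd}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dg}{\dim_\Gamma}
\newcommand{\Hb}{H^0_{(2)}}
\newcommand{\hb}{h^0_{(2)}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tY}{\tilde{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title[A Brunn--Minkowski inequality for plurigenera]{A Brunn--Minkowski inequality for plurigenera and the Iitaka fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I: X \rightarrow S$ be the Iitaka fibration of a smooth projective variety, and let $d\geq 1$ be the dimension of the Shafarevich variety of $S$. We prove that $P_{a+b}(X)^{1/d} \geq P_a(X)^{1/d} + P_b(X)^{1/d}$ whenever $a,b \geq 2$ and $P_a(X), P_b(X)$ are nonzero. The proof rests on an exact interpolation theorem for $L^2$ sections at random fat points of an infinite covering. As an application, a fibration $X \rightarrow Y$ with general fiber $F$, over a variety of general type with generically large fundamental group, satisfies $P_m(X) \geq P_m(F)P_{m-1}(Y)$ for $m\geq 3$.
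\end{abstract}

\maketitle

\section{Introduction}
\textbf{Conventions:}
All varieties are complex. We write $P_m(X)=h^0(X,mK_X)$ and, for an $n$-fold, $\vol(X)=\lim n!P_m(X)/m^n$. A \textbf{fibration} is a surjective morphism with connected fibers. We choose models on which the Iitaka fibration $I:X\rightarrow S$ is a morphism and $S$ is smooth. A \textbf{covering} $\tY\rightarrow Y$ is connected, unramified and Galois, with a possibly infinite group $\Gamma$. Its \textbf{Shafarevich dimension} $\sd(\tY)$ is the codimension of the largest compact analytic subvariety through a very general point of $\tY$. The covering is \textbf{generically large} if $\sd(\tY)=\dim Y$. For the universal covering we write $\sd(Y)$. This number is at least the Albanese dimension of $Y$, and it is zero exactly when $\pi_1(Y)$ is finite.

For a morphism $\alpha:X\rightarrow A$ to an abelian variety and a line bundle $L$ on $X$, put
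$$V^0(L,\alpha)=\{Q\in \mathrm{Pic}^0(A)\mid h^0(L\otimes \alpha^*Q)\neq 0\},\qquad h^0_\alpha(L)=\min_Q h^0(L\otimes \alpha^*Q).$$
The first is the cohomological support locus, and the second is the continuous rank. The following results show how the topology of $X$ forces the existence of sections.

\begin{Theorem}\label{known}
Let $X$ be a smooth projective $n$-fold with $\kappa(X)\geq 0$.

(1) (\cite{CH1}, \cite{ZL}) If $X$ has maximal Albanese dimension and $m=1$, or more generally under positivity assumptions on the Albanese fibration and on $m$, the components of $V^0(\omega_X^m,\mathrm{alb}_X)$, translated to the origin, generate $I^*\mathrm{Pic}^0(S)$.

(2) (\cite{Ko1}, \cite{Ko2}) If $X$ is of general type and $\pi_1(X)$ is generically large, then $P_m(X)\geq 1$ for $m\geq 2$ and $P_m(X)\geq 2$ for $m\geq 4$.

(3) (\cite{Pa}, \cite{Ba}, \cite{ZT}, \cite{BPS}) If $\alpha$ is generically finite, then $\vol(L)\geq n!\,h^0_\alpha(L)$.
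\end{Theorem}

For $m\geq 2$, the loci in (1) are described without assumptions in \cite{LPS}. By (1), the topology of the Iitaka base governs which twists of $\omega_X^m$ have sections. We show that it also governs how fast the plurigenera grow, starting from the second one, and that the whole fundamental group contributes.

\begin{Theorem}\label{main}
Let $X$ be a smooth projective variety with Iitaka fibration $I:X\rightarrow S$, and suppose that $d=\sd(S)\geq 1$. If $a,b\geq 2$ and $P_a(X),P_b(X)>0$, then
$$P_{a+b}(X)^{1/d}\ \geq\ P_a(X)^{1/d}+P_b(X)^{1/d}.$$
Moreover $\sd(S)\geq \kappa(X)-\kappa(F)$, where $F$ is a connected component of a general fiber of the Albanese map of $X$.
\end{Theorem}

\begin{Corollary}\label{growth}
If $m\geq 2$ and $P_m(X)>0$, then $P_{km}(X)\geq k^{\sd(S)}P_m(X)$ for all $k\geq 1$. Hence
$$\kappa(X)-\kappa(F)\ \leq\ \sd(S)\ \leq\ \log_2\big(P_{2m}(X)/P_m(X)\big),$$
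and $\pi_1(S)$ is finite if $P_{2m}(X)<2P_m(X)$. An $n$-fold of general type with generically large fundamental group satisfies $P_{2k}\geq k^n$ and $\vol\geq n!/2^n$.
\end{Corollary}

Thus the bound $P_4\geq 2$ of Theorem \ref{known} (2) becomes $P_4\geq 2^n$. Our application is a form of Iitaka's inequality which holds for each plurigenus separately.

\begin{Theorem}\label{fib}
Let $f:X\rightarrow Y$ be a fibration of smooth projective varieties with general fiber $F$. Suppose that $Y$ is of general type, of dimension $n\geq 1$, and has generically large fundamental group (for instance, maximal Albanese dimension). Then
$$P_m(X)\ \geq\ P_m(F)\,\frac{(m-1)^n\vol(Y)}{n!}\quad\text{for }m\geq 2,$$
and
$$P_m(X)\ \geq\ P_m(F)\,P_{m-1}(Y)\quad\text{for }m\geq 3.$$
\end{Theorem}

We add some comments on these statements.

(1) Theorem \ref{main} is sharp: for every $d$ there are varieties with equality for all $a,b$. It fails for $a=b=1$, and it fails with $\sd(X)$ in place of $\sd(S)$. In Theorem \ref{fib}, $P_{m-1}(Y)$ cannot be replaced by $P_m(Y)$ for any $m$. See Section \ref{eg}.

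(2) We assume neither the existence of good minimal models nor residual finiteness of the fundamental group. So we cannot pass to finite \'etale covers of large degree, which is the basic step of \cite{Pa} and \cite{Ba}.

(3) The Brunn--Minkowski inequality for volumes (see \cite{KK}) is an asymptotic statement, whereas Theorem \ref{main} concerns individual plurigenera. The closest earlier results that we know are Theorem \ref{known} and \cite{CH2}, which draws conclusions on the Albanese map from $P_m=1$ and from $P_m=P_{2m}=1$. The plan of the proof of Theorem \ref{fib}, weak positivity followed by nonvanishing on the base, is Koll\'ar's \cite{Ko1}.

Theorem \ref{main} comes from an inequality for arbitrary line bundles. Let $\hb(\tX,L)$ be the von Neumann dimension of the space of $L^2$ holomorphic sections of $L$ on a covering $\tX$.

\begin{Theorem}\label{bm}
Let $\tX$ be a covering of a smooth projective variety $X$, and let $1\leq d\leq\sd(\tX)$. If $L_1,L_2$ are line bundles on $X$ with $\hb(\tX,L_i)>0$, then
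$$\hb(\tX,L_1+L_2)^{1/d}\ \geq\ \hb(\tX,L_1)^{1/d}+\hb(\tX,L_2)^{1/d}.$$
In particular, if $\alpha:X\rightarrow A$ has image of dimension $d\geq1$ and $V^0(L_i,\alpha)=\mathrm{Pic}^0(A)$ for $i=1,2$, then
$h^0_\alpha(L_1+L_2)^{1/d}\geq h^0_\alpha(L_1)^{1/d}+h^0_\alpha(L_2)^{1/d}$.
\end{Theorem}

Iterating it recovers Theorem \ref{known} (3). The main new tool is Theorem \ref{interp}: on a generically large covering, random fat points impose exactly the expected number of conditions on any invariant space of $L^2$ sections. Up to a normalization, the $n$-th root of the dimension of such a space is therefore the largest multiplicity that its sections can have at sparse random points. Multiplicities add under multiplication, and this gives the inequality. In one variable, random zero sets of such spaces have been studied by other methods, for instance in \cite{CLP}.

Our results count pluricanonical forms, but they do not show that these forms separate points. The following non-abelian analogue of \cite{CH1} and \cite{JLT} is not settled here.

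\begin{Problem}
Is there an integer $m$, independent of the dimension, such that $|mK_X|$ is birational for every $X$ of general type with generically large fundamental group?
\end{Problem}

\section{Preliminaries}

\subsection{The Shafarevich dimension}\label{shaf}
Let $\tY\rightarrow Y$ be a covering of a smooth projective variety. By \cite{Ca} and \cite{Ko1}, there is a dominant rational map $Y\dashrightarrow W$ with the following property: an irreducible subvariety through a very general point $y$ lifts to a compact subvariety of $\tY$ if and only if it lies in the fiber through $y$. We have $\dim W=\sd(\tY)$. Two consequences will be used.

(1) If $X\rightarrow Y$ is a fibration, then $\tX=X\times_Y\tY$ is a covering of $X$ with $\sd(\tX)\geq\sd(\tY)$. Indeed, compact subvarieties of $\tX$ have compact images in $\tY$.

(2) If $1\leq \sd(\tY)<\dim Y$ and $T$ is a very general hyperplane section, then the preimage $\tilde T$ is connected by the Lefschetz theorem. Also $\sd(\tilde T)\geq\sd(\tY)$, because $T$ dominates $W$.

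\subsection{Random subspaces}\label{rand}
Let $\Gamma$ be a countable group and $\Xi$ a standard probability space. Give $\Omega=\Xi^\Gamma$ the product measure and the action $(\gamma\omega)_{\gamma'}=\omega_{\gamma^{-1}\gamma'}$. We consider Hilbert spaces of the form $\ell^2(\Gamma)\otimes\mathcal H_0$, with $\mathcal H_0$ separable.

\begin{Definition}
A \emph{random operator} is a measurable, uniformly bounded family $G=(G_\omega)_{\omega\in\Omega}$ of operators between such spaces, with $G_{\gamma\omega}=\gamma G_\omega\gamma^{-1}$. If $G\geq 0$ has blocks $G_{\gamma,\gamma'}$, put $\tau(G)=\mathbb E\operatorname{Tr}G_{1,1}$. A \emph{random subspace} $V$ is a family of closed subspaces whose orthogonal projections $P_V$ form a random operator. Put $\dg V=\tau(P_V)$.
\end{Definition}

This is the usual trace on a crossed product (see \cite{AL}, Sec.~5). It is faithful and normal, and $\tau(G^*G)=\tau(GG^*)$ by invariance of the measure. A closed $\Gamma$-invariant subspace is a constant random subspace, and then $\dg$ is the dimension of \cite{At}. We use the following standard properties.
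\begin{itemize}
\item[(D1)] $\dg V=\dg(V\cap\ker G)+\dg\overline{G(V)}$, by polar decomposition.
\item[(D2)] $\dg$ is continuous along decreasing sequences of finite dimension.
\item[(D3)] If $\Gamma$ is infinite, the action on $\Omega$ is ergodic. So $\dg V>0$ if and only if $V\neq0$ almost surely.
\item[(D4)] If $G\geq0$ and $0<\tau(G)<\infty$, then $\dg\overline{\operatorname{im}G}\geq\tau(G)^2/\tau(G^2)$, by the Cauchy--Schwarz inequality.
\end{itemize}
Dimensions do not change when $\Xi$ is replaced by a product $\Xi\times\Xi'$.

\subsection{$L^2$ sections}
Metrics on coverings are always pulled back from the base, and pull-backs of bundles and maps keep their names. Let $\Hb(\tY,L)$ be the space of $L^2$ holomorphic sections of $L$. Its dimension $\hb(\tY,L)=\dg\Hb(\tY,L)$ is finite \cite{At}. For a compact set $Q\subset\tY$ and $k\geq 0$, Cauchy's estimates give
\begin{equation}\label{cauchy}
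\sum_{\gamma\in\Gamma}\|s\|^2_{C^k(\gamma Q)}\leq C\|s\|^2\qquad\text{for } s\in\Hb(\tY,L).
\end{equation}
So $L^2$ sections tend to zero at infinity, and multiplication of $L^2$ sections is a continuous bilinear map to $L^2$ sections. Restriction to the preimage of a smooth divisor is bounded. So is division by the equation of that divisor, on the sections which vanish along it.

\begin{Theorem}[\cite{CD}, \cite{Ey}]\label{serre}
Let $f:X\rightarrow Y$ be a morphism of smooth projective varieties, $\tY$ a covering of $Y$ and $\tX=X\times_Y\tY$. If $L$ is a line bundle on $X$ and $H$ is ample on $Y$, then $\hb(\tX,L+kf^*H)=h^0(X,L+kf^*H)$ for $k\gg0$.
\end{Theorem}

This combines the $L^2$ Serre vanishing theorem and the $L^2$ index theorem for the coherent sheaf $f_*L\otimes H^k$ with the compatibility of $L^2$ cohomology with direct images (\cite{CD}, Prop.~3.3).

We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

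\begin{Theorem}[\cite{De1}, \cite{De2}]\label{est}
Let $M$ be a covering of a smooth projective variety. Let $N$ be a line bundle with a singular metric $h$ of curvature $\geq\theta$, where $\theta$ is a smooth semipositive $(1,1)$-form.

(1) Let $\beta$ be a smooth $(0,1)$-form with $i\bar\beta\wedge\beta\leq C\theta$. Let $\sigma$ be a section of $K_M+N$ which is $L^2$ for $h$ on the support of $\beta$. If $\beta\wedge\sigma$ is $\bar\partial$-closed, then $\beta\wedge\sigma=\bar\partial w$ with $w$ square integrable for $h$.

(2) Let $T=\{t=0\}$ be a smooth divisor on which $h$ is not identically singular. Suppose that $\mathcal O(T)$ has a smooth metric with $|t|$ bounded and curvature $\leq C\theta$. Then every holomorphic section of $K_T+N|_T$ which is $L^2$ for $h$ extends to an $L^2$ holomorphic section of $K_M+T+N$.
\end{Theorem}

These are the theorems of H\"ormander--Demailly and Ohsawa--Takegoshi--Manivel on Stein manifolds. They apply to $M$ because the complement of the preimage of an ample divisor is Stein, and $L^2$ solutions extend across a divisor.

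\subsection{Results on adjoint bundles}
\begin{Definition}
An \emph{adjoint datum} $(f,N,\Delta,A)$ on $Y$ consists of
\begin{itemize}
\item a surjective morphism $f:X\rightarrow Y$ of smooth projective varieties and a line bundle $N$ on $X$,
\item a $\QQ$-divisor $\Delta$ on $X$ with simple normal crossing support and coefficients in $[0,1)$,
\item an ample $\QQ$-divisor $A$ on $Y$ such that $N\sim_{\QQ}f^*A+\Delta$.
\end{itemize}
\end{Definition}

Fix a K\"ahler form $\omega_A\in c_1(A)$. Then $N$ has a singular metric $h_N$ of curvature $f^*\omega_A+[\Delta]$. Compared with a smooth metric, $h_N$ is locally integrable and bounded below. By \eqref{cauchy}, it therefore defines the same $L^2$ holomorphic sections on $\tX=X\times_Y\tY$ as a smooth metric. The next statement is a variant of the $L^2$ index computations in \cite{Ko2}.

\begin{Proposition}\label{index}
For every adjoint datum and every covering $\tY$, we have $\hb(\tX,K_X+N)=h^0(X,K_X+N)$.
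\end{Proposition}
\begin{proof}
We use induction on $\dim Y$, allowing the varieties and the covering to be disconnected. If $\dim Y=0$, the covering is trivial and there is nothing to prove.

Otherwise let $H$ be a general member of a sufficiently ample linear system on $Y$, and put $T=f^*H$. The datum restricts to an adjoint datum for $T\rightarrow H$. By Theorem \ref{est} (2) with $\theta=f^*\omega_A$, the sequence
$$0\rightarrow K_X+N\rightarrow K_X+T+N\rightarrow K_T+N|_T\rightarrow0$$
remains exact on taking $\Hb$, and also on taking $H^0$. We have $\hb=h^0$ for the middle term by Theorem \ref{serre}, and for the last term by induction. Now apply (D1).
\end{proof}

The next two lemmas produce jets. Results of this kind go back to \cite{Ko2} and \cite{Ta}.

\begin{Lemma}\label{weight}
Let $\omega$ be a K\"ahler form on $Y$, and let $y\in\tY$ lie on no compact subvariety of positive dimension. For all $c,\eta>0$ there is a quasi-plurisubharmonic function $\psi\leq0$ on $\tY$ such that
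\begin{itemize}
\item $dd^c\psi\geq-\eta\omega$,
\item $\psi$ is smooth on a punctured neighborhood of $y$,
\item $\psi\leq c\log|z|^2+O(1)$ in coordinates $z$ centered at $y$.
\end{itemize}
\end{Lemma}
\begin{proof}
Take a positive line bundle $L$ on $Y$ so ample that $\Hb(\tY,L)$ has no base points, which is possible by Theorem \ref{est} (1). Its Bergman function is continuous, positive and $\Gamma$-invariant. So for each point $x$ there is a section $s_x$ with $|s_x(x)|=1$ and $\|s_x\|\leq C$.

It follows that the restriction of $\Hb(\tY,L)$ to a closed non-compact subset has infinite rank. Otherwise the restrictions of the $s_x$ would form a bounded set in a finite-dimensional space of sections tending to zero at infinity, and they would tend to zero uniformly.

The sections vanishing to order at least $j$ at $y$ form a subspace of finite codimension. Hence their common zero set has no non-compact component, and $y$ is isolated in it. Choose finitely many such sections $s_i$ with an isolated common zero at $y$. For large $j$, the function $\psi=\frac cj\log\sum|s_i|^2-\mathrm{const}$ has the required properties.
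\end{proof}

\begin{Lemma}\label{jets}
Let $(f,N,\Delta,A)$ be an adjoint datum on $Y$, with $n=\dim Y$, and let $\tY$ be generically large. Let $\varphi$ be quasi-plurisubharmonic and bounded above on $\tY$, with $dd^c\varphi\geq-(1-\eta)\omega_A$ for some $\eta>0$. Let $y\in\tY$ be a very general point near which $\varphi$ is bounded.

For every $k$ and every holomorphic section $\sigma$ of $K_X+N$ near $f^{-1}(y)$, there is $s\in\Hb(\tX,K_X+N)$ such that $\int|s|^2e^{-\varphi\circ f}<\infty$ and $s-\sigma$ vanishes to order at least $k$ along $f^{-1}(y)$.
\end{Lemma}
\begin{proof}
Here very general means that $f$ is smooth over $y$ and that Lemma \ref{weight} applies. Take $\psi$ with $c=k+n$ and $dd^c\psi\geq-\frac\eta2\omega_A$. The metric $h_Ne^{-(\varphi+\psi)\circ f}$ has curvature $\geq\frac\eta2f^*\omega_A$.

Let $\chi$ be a cut-off function with small support, equal to $1$ near $y$. By Theorem \ref{est} (1) we can solve $\bar\partial w=f^*\bar\partial\chi\wedge\sigma$ with $w$ square integrable for this metric. Near $f^{-1}(y)$ the section $w$ is holomorphic and $\int|w|^2|z\circ f|^{-2(k+n)}<\infty$. So $w$ vanishes to order at least $k$ along $f^{-1}(y)$. Take $s=(\chi\circ f)\sigma-w$.
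\end{proof}

\subsection{Results on the Iitaka fibration}
\begin{Proposition}\label{pluri}
Suppose $\kappa(X)\geq1$. Let $\tilde S$ be the universal covering of $S$. For suitable birational models of $X$ and $S$, and $\tX=X\times_S\tilde S$, we have $\hb(\tX,mK_X)=P_m(X)$ for all $m\geq2$.
\end{Proposition}
\begin{proof}
The canonical ring is finitely generated \cite{BCHM}. So we may assume that $K_X\sim_{\QQ}I^*P+Z$, where $P$ is nef and big, $Z\geq0$, and $kqZ$ is the fixed part of $|kqK_X|$ for some fixed $q$ and all $k\geq1$. There is an effective divisor $E$ such that $P-\epsilon E$ is ample for all small $\epsilon>0$. We may assume that $Z+I^*E$ has simple normal crossing support.

Put $N=(m-1)K_X-\lfloor(m-1)Z\rfloor$. For small rational $\epsilon$, this line bundle belongs to an adjoint datum with
$$A=(m-1)(P-\epsilon E),\qquad \Delta=\{(m-1)Z\}+(m-1)\epsilon I^*E.$$
Every section of $mK_X$ on $X$ has divisor $\geq mZ$. By Proposition \ref{index}, it suffices to prove the same for every nonzero $s\in\Hb(\tX,mK_X)$. We use Poincar\'e series, as in \cite{Gr}.

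Let $\{t=0\}$ be a component of $Z$, with coefficient $e$, in a small chart around a general point. On the sheets over this chart write $s=t^\nu c_\gamma$ ($\gamma\in\Gamma$), with $\nu$ maximal. Choose $x\in\{t=0\}$ such that the sequence $(c_\gamma(x))\in\ell^2(\Gamma)$ is nonzero. For $k\geq2$, the series $\sum_\gamma\gamma^*s^{kq}$ converges to a section of $kqmK_X$ on $X$, which equals $t^{kq\nu}\sum c_\gamma^{kq}$ in the chart.

Only finitely many $c_\gamma(x)$ have maximal modulus. For suitable large $k$, their $kq$-th powers all have argument near $0$ and dominate the rest of the sum. For such $k$ we have $\sum c_\gamma(x)^{kq}\neq0$. Hence $kq\nu\geq kqme$, that is, $\nu\geq me$.
\end{proof}

\begin{Lemma}\label{alb}
With $F$ as in Theorem \ref{main}, $\sd(S)\geq\kappa(X)-\kappa(F)$.
\end{Lemma}
\begin{proof}
A very general fiber $G$ of $I$ has Kodaira dimension $0$. By \cite{Ka}, it maps onto a translate of an abelian subvariety $K\subset\mathrm{Alb}(X)$, and $K$ does not depend on $G$. We get a morphism $S\rightarrow\mathrm{Alb}(X)/K$ whose image has dimension $e=\dim X-\dim F-\dim K$. So $\sd(S)\geq e$.

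The general fibers of $I|_F$ have dimension at most $\dim G-\dim K$. Since $K_F=K_X|_F$, we obtain
$$\kappa(F)\geq\dim I(F)\geq\dim F-\dim G+\dim K=\kappa(X)-e.\qedhere$$
\end{proof}

\section{The main theorem}

\subsection{Random fat points}
In this subsection $\tY$ is a generically large covering of an $n$-fold $Y$, with $n\geq1$. In particular $\Gamma$ is infinite. Fix a ball $B\subset\tY$ whose closure lies in a coordinate ball that maps injectively to $Y$. Let $(u_\gamma,b_\gamma)_{\gamma\in\Gamma}$ be independent and uniformly distributed in $[0,1]\times B$. Put
$$\Lambda_u=\{\gamma b_\gamma\mid u_\gamma\leq u\},\qquad 0\leq u\leq1.$$
This is a random discrete set with, on average, $u$ points per fundamental domain.

Let $\mathcal H$ be a space of $L^2$ sections on $\tY$, or on $X\times_Y\tY$ for some $X\rightarrow Y$. Let $T_b:\mathcal H\rightarrow\CC^r$ ($b\in B$) be a continuous family of linear maps with
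\begin{equation}\label{bessel}
\sum_\gamma\sup_b\|T_b\gamma^{-1}s\|^2\leq C\|s\|^2 .
\end{equation}
Let $V\subset\mathcal H$ be a random subspace which depends only on an auxiliary Bernoulli shift, independent of the $(u_\gamma,b_\gamma)$. Define
$$V_u=\{s\in V\mid T_{b_\gamma}\gamma^{-1}s=0\text{ whenever }u_\gamma\leq u\}.$$
This is a random subspace over the product of the two shifts.

\begin{Lemma}\label{count}
(1) If almost surely $\operatorname{rank}T_b|_V\leq J$ for all $b$, then $\dg V_u\geq\dg V-uJ$.

(2) Suppose that for each $t<u$, almost surely $T_b(V_t)=\CC^r$ for almost all $b\in B$. Then $\dg V_u=\dg V-ur$.
\end{Lemma}
\begin{proof}
(1) $V_u$ is the kernel on $V$ of the random operator $s\mapsto(T_{b_\gamma}\gamma^{-1}s)_{u_\gamma\leq u}$. Its image lies in $\bigoplus_{u_\gamma\leq u}T_{b_\gamma}\gamma^{-1}V\subset\ell^2(\Gamma)\otimes\CC^r$, which has dimension at most $uJ$. Apply (D1).

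(2) Put $\delta(t)=\dg V_t$. As in (1), $0\leq\delta(t)-\delta(t+\epsilon)\leq\epsilon r$. So $\delta$ is Lipschitz, and it suffices to show that its right derivative is $-r$ at each $t<u$. The computation is analogous to Russo's formula in percolation.

Let $R_\gamma=T_{b_\gamma}\gamma^{-1}P_{V_t}$. On the event $u_1>t$, the space $V_t$ does not depend on $b_1$. By the hypothesis and Fubini's theorem, $R_1$ is almost surely surjective on this event.

Fix $\lambda>0$, and call $\gamma$ \emph{good} if $u_\gamma>t$ and $R_\gamma R_\gamma^*\geq\lambda$. The probability that $1$ is good is $(1-t)p_\lambda$, where $p_\lambda\rightarrow1$ as $\lambda\rightarrow0$. We take $\lambda$ so small that $p_\lambda>0$. For good $\gamma$ put $Q_\gamma=(R_\gamma R_\gamma^*)^{-1/2}R_\gamma$. Then $Q_\gamma Q_\gamma^*$ is the identity of $\CC^r$. If $1$ is good, \eqref{bessel} bounds the Hilbert--Schmidt norms:
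\begin{equation}\label{hs}
\sum_{\gamma\text{ good}}\|Q_\gamma Q_1^*\|^2_{HS}\leq Cr/\lambda .
\end{equation}

Let $E$ be the set of good $\gamma$ with $u_\gamma\leq t+\epsilon$. Consider the random operators $Q=(Q_\gamma)_{\gamma\in E}:\mathcal H\rightarrow\ell^2(\Gamma)\otimes\CC^r$ and $G=QQ^*$. Condition on $V$, on all the $b_\gamma$, and on the set $\{\gamma\mid u_\gamma\leq t\}$. These data determine the good elements and the $Q_\gamma$. Each good element then belongs to $E$ independently, with probability $\epsilon/(1-t)$. Using \eqref{hs} for the off-diagonal blocks, we get
$$\tau(G)=\epsilon p_\lambda r,\qquad\tau(G^2)\leq\epsilon p_\lambda r+\frac{\epsilon^2}{(1-t)^2}\cdot\frac{Cr}{\lambda}.$$
We have $Q=QP_{V_t}$ and $Q(V_{t+\epsilon})=0$. So (D1) and (D4) give
$$\delta(t)-\delta(t+\epsilon)\geq\dg\overline{\operatorname{im}G}\geq\epsilon p_\lambda r\,(1-O(\epsilon)).$$
Divide by $\epsilon$, let $\epsilon\rightarrow0$, and then let $\lambda\rightarrow0$.
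\end{proof}

Now let $L$ be a line bundle on $Y$. By the \emph{$k$-jet} of a section at a point we mean its class modulo the $k$-th power of the maximal ideal. The $k$-jets form a space of dimension
$$\nu(k)=\binom{k+n-1}{n}=\frac{k^n}{n!}+O(k^{n-1}).$$
Taking the $k$-jet at $b$ defines a family $T_b$, which satisfies \eqref{bessel} by \eqref{cauchy}. For this family we write $V_{k,u}$ instead of $V_u$. It consists of the sections in $V$ with multiplicity at least $k$ at every point of $\Lambda_u$.

The key fact is the following, which is proved in Sec.~\ref{post}.

\begin{Proposition}\label{full}
Let $V\subset\Hb(\tY,L)$ be a random subspace with $\dg V>0$. Almost surely, for every $k$, $V$ generates all $k$-jets at almost every point of $\tY$.
\end{Proposition}

\begin{Theorem}\label{interp}
Let $V\subset\Hb(\tY,L)$ be a closed $\Gamma$-invariant subspace. For all $k\geq1$ and $0\leq u\leq1$,
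$$\dg V_{k,u}=\max\{0,\ \dg V-u\,\nu(k)\}.$$
In particular, $V_{k,u}\neq0$ almost surely if $u\,\nu(k)<\dg V$, and $V_{k,u}=0$ almost surely otherwise.
\end{Theorem}
\begin{proof}
The function $t\mapsto\dg V_{k,t}$ is continuous and non-increasing. Whenever it is positive, Proposition \ref{full} applies to the random subspace $V_{k,t}$. By Lemma \ref{count} (2), the function therefore has slope $-\nu(k)$ until it reaches $0$. The last assertion follows from (D3).
\end{proof}

\subsection{Proof of Theorem \ref{bm}}
For the induction we prove a statement about subspaces.

\begin{Theorem}\label{sub}
Let $\tX$ be a covering of $X$, and let $1\leq d\leq\sd(\tX)$. Let $V_i\subset\Hb(\tX,L_i)$ ($i=1,2$) and $V\subset\Hb(\tX,L_1+L_2)$ be nonzero closed invariant subspaces with $V_1\cdot V_2\subset V$. Then
$$(\dg V)^{1/d}\geq(\dg V_1)^{1/d}+(\dg V_2)^{1/d}.$$
\end{Theorem}
\begin{proof}
We use induction on $n=\dim X$.

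Suppose first that $\tX$ is generically large. For small $u>0$, let $k_i$ be the largest integer with $u\,\nu(k_i)<\dg V_i$. Then $u^{1/n}k_i\rightarrow(n!\dg V_i)^{1/n}$ as $u\rightarrow0$. By Theorem \ref{interp}, almost surely $V_i$ contains a nonzero section with multiplicity at least $k_i$ on $\Lambda_u$. The product of these two sections is a nonzero element of $V_{k_1+k_2,u}$. By Theorem \ref{interp} again,
$$u\,\nu(k_1+k_2)<\dg V.$$
Letting $u\rightarrow0$ gives the inequality with exponent $1/n$. Raising it to the power $n/d\geq1$ gives the inequality with exponent $1/d$.

Suppose now that $\sd(\tX)<n$. Let $T=\{t=0\}$ be a very general hyperplane section, so that $\sd(\tilde T)\geq d$ by Sec.~\ref{shaf}. Filter each space by the order of vanishing along $\tilde T$. Let
$$V_1^i\subset\Hb(\tilde T,(L_1-iT)|_T)$$
be the closure of the set of restrictions $(s/t^i)|_{\tilde T}$, where $s\in V_1$ vanishes to order at least $i$. Define $V_2^j$ and $V^l$ in the same way. By (D1) and (D2), the dimension of each space is the sum of the dimensions of its graded pieces. Also $V_1^i\cdot V_2^j\subset V^{i+j}$.

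Put $x_i=(\dg V_1^i)^{1/d}$ and $y_j=(\dg V_2^j)^{1/d}$. These sequences tend to $0$, so they have maxima $x$ and $y=y_{j_0}$. Put $v_1=(\dg V_1)^{1/d}$ and $v_2=(\dg V_2)^{1/d}$. By symmetry we may assume $y/x\geq v_2/v_1$. If $x_i>0$, the induction hypothesis gives
$$\dg V^{i+j_0}\geq(x_i+y)^d\geq x_i^d\,(1+v_2/v_1)^d.$$
Summing over $i$, we get $\dg V\geq v_1^d(1+v_2/v_1)^d=(v_1+v_2)^d$.
\end{proof}

The first assertion of Theorem \ref{bm} is the case of the complete spaces.

For the second, let $\Gamma$ be the image of $\pi_1(X)$ in $\pi_1(A)$. The corresponding covering $\tX$ maps to the universal covering of $A$, which is a vector space. So $\sd(\tX)\geq\dim\alpha(X)$. The Fourier transform on $\Gamma$ decomposes $\Hb(\tX,L)$ as the direct integral of the spaces $H^0(X,L\otimes Q)$, where $Q$ runs over the unitary characters of $\Gamma$. Hence $\hb(\tX,L)$ is the generic value of $h^0(L\otimes Q)$, which is $h^0_\alpha(L)$. \qed

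\subsection{Proof of Theorem \ref{main} and Corollary \ref{growth}}
Plurigenera and $\sd(S)$ are birational invariants, so we may use the models of Proposition \ref{pluri}. The covering $\tX=X\times_S\tilde S$ has $\sd(\tX)\geq d$ by Sec.~\ref{shaf}, and $\hb(\tX,mK_X)=P_m(X)$ for $m\geq2$. Apply Theorem \ref{bm} to $aK_X$ and $bK_X$. Together with Lemma \ref{alb}, this proves Theorem \ref{main}.

The inequality $P_{km}\geq k^{\sd(S)}P_m$ is trivial if $\sd(S)=0$. Otherwise it follows by induction on $k$. For the last assertion of the corollary, take $m=2$ and use $P_2\geq1$ from Theorem \ref{known} (2). \qed

\subsection{Proof of Proposition \ref{full}}\label{post}
The idea is that a space which misses some jets satisfies a differential equation, and then has too many highly singular sections. We take the variables $(u_\gamma,b_\gamma)$ independent of $V$. There are three steps.

Step 1: There is a constant $C_1$, depending only on $L$ and $\tY$, with the following property. If almost surely some nonzero $s\in\Hb(\tY,L)$ has multiplicity at least $k$ on $\Lambda_u$, then $u\,\nu(k)\leq C_1$.

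Let $M=K_Y+A$, where $A$ is an ample line bundle. By Lemma \ref{jets} with $f=\mathrm{id}$ and $\varphi=0$, the space $\Hb(\tY,M)$ generates all jets at very general points. Put $U=\Hb(\tY,L+M)$. For $t\leq u$, the space $U_{k,t}$ contains $s\cdot\Hb(\tY,M)$. So it generates all $k$-jets at every very general point where $s\neq0$. Lemma \ref{count} (2) gives $0\leq\dg U-u\,\nu(k)$. Take $C_1=\dg U$.

Step 2: Let $J_k$ be the largest rank of the $k$-jet map of $V$ at a point of $\tY$. If $J_{k_0}<\nu(k_0)$ for some $k_0$, then $J_k\leq C_2k^{n-1}$ for all $k\geq 1$.

The largest rank is attained outside a proper analytic subset. It is a $\Gamma$-invariant random variable, so it is almost surely constant.

On a dense open set, the $k_0$-jets of $V$ form a proper holomorphic subbundle of the jet bundle. Locally we can choose a nonzero holomorphic linear form vanishing on this subbundle. It is a differential operator $D$, of some order $e<k_0$, with $DV=0$.

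Choose a point where the principal symbol of $D$ is nonzero and where the rank $J_k$ is attained. A nonzero constant coefficient operator, homogeneous of order $e$, maps the forms of degree $j+e$ onto the forms of degree $j$. So $D$ maps the $k$-jets at this point onto the $(k-e)$-jets. The jets of $V$ lie in the kernel. Thus for $k>k_0$,
$$J_k\leq\nu(k)-\nu(k-k_0)=O(k^{n-1}).$$

Step 3: $J_k=\nu(k)$ for all $k$.

Suppose not, and take $C_2\geq\dg V$ as in Step 2. Put
$$u=\frac{\dg V}{2C_2k^{n-1}}<1.$$
By Lemma \ref{count} (1), $\dg V_{k,u}\geq\frac12\dg V>0$. So $V_{k,u}\neq0$ almost surely, and Step 1 gives $u\,\nu(k)\leq C_1$. But $u\,\nu(k)$ tends to infinity with $k$. This contradiction proves the proposition. \qed

\section{Fibrations over varieties with generically large fundamental group}

Throughout this section $Y$ is a smooth projective variety of dimension $n\geq1$, and its universal covering $\tY$ is generically large. We first make Koll\'ar's nonvanishing theorem quantitative.

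\begin{Theorem}\label{lower}
Let $(f,N,\Delta,A)$ be an adjoint datum on $Y$, and let $r$ be the rank of $\mathcal F=f_*(K_X+N)$. Then $h^0(X,K_X+N)\geq r\,A^n/n!$.
\end{Theorem}
\begin{proof}
We may assume $r>0$. On a general fiber of $f$, choose $r$ points which impose independent conditions on the sections of $K_X+N$. Extend them to local holomorphic sections $\xi_1,\dots,\xi_r$ of $f$. We can choose the ball $B$ so that, over a neighborhood of its closure, $f$ is smooth and $\sigma\mapsto(\sigma\circ\xi_i)$ identifies $\mathcal F$ with $\mathcal O^{\oplus r}$.

Put $V=\Hb(\tX,K_X+N)$. For $j\geq1$, let $T_b:V\rightarrow\CC^{r\nu(j)}$ record the $j$-jets at $b$ of the $s\circ\xi_i$. This family satisfies \eqref{bessel}.

Fix $0<\eta<1$ and a large divisible integer $l$. By Theorem \ref{serre},
$$w:=\hb(\tY,lA)=l^nA^n/n!+O(l^{n-1}).$$
For large $j$, put
$$k=\Big\lceil\frac{l(j+n)}{1-\eta}\Big\rceil,\qquad u=\frac{w}{\nu(k)+1}<1.$$
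By Theorem \ref{interp}, almost surely there is a nonzero $g\in\Hb(\tY,lA)$ with multiplicity at least $k$ on $\Lambda_u$. Using the metric of curvature $l\omega_A$, put $\varphi=\frac{1-\eta}{l}\log|g|^2$. This function is bounded above and satisfies $dd^c\varphi\geq-(1-\eta)\omega_A$.

Near each point of $\Lambda_u$ we have $\varphi\leq(j+n)\log|z|^2+O(1)$. So every $s\in V$ with $\int|s|^2e^{-\varphi\circ f}<\infty$ vanishes to order at least $j$ along the fibers over $\Lambda_u$, and hence lies in $V_u$. By Lemma \ref{jets}, $T_b(V_u)=\CC^{r\nu(j)}$ for every very general $b$ with $g(b)\neq0$. The same holds for $V_t\supset V_u$ when $t<u$. Lemma \ref{count} (2) and Proposition \ref{index} now give
$$h^0(X,K_X+N)=\dg V\geq u\,r\,\nu(j).$$
As $j\rightarrow\infty$, the right side tends to $rw(1-\eta)^n/l^n$. Finally let $l\rightarrow\infty$ and $\eta\rightarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fib}]
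We may assume $P_m(F)>0$, and we may change $X$ and $Y$ birationally. Fix $\epsilon>0$. We arrange the following three conditions, in this order.
\begin{itemize}
\item[(a)] $K_Y\sim_{\QQ}A_0+E_0$, where $A_0$ is ample, $E_0\geq0$ and $A_0^n>\vol(Y)-\epsilon$. This is Fujita approximation (\cite{La}, Theorem 11.4.4). After a small perturbation of $A_0$, it remains true on every higher model of $Y$.
\item[(b)] Every divisor of $X$ whose image in $Y$ has codimension at least $2$ is exceptional over the original $X$ (\cite{Vi}, Lemma 7.3). So $h^0(mK_X+E)=P_m(X)$ for every effective divisor $E$ with such components. This remains true after blowing up $X$.
\item[(c)] For $\mathcal E=f_*\omega_{X/Y}^m$, the image of $f^*\mathcal E\rightarrow\omega^m_{X/Y}$ is $\omega^m_{X/Y}(-Z)$, where $Z$ is a divisor with simple normal crossing support.
\end{itemize}

Let $H$ be ample on $Y$, and let $a$ be a large integer. The sheaf $\mathcal E$ is weakly positive (\cite{Vi}, Theorem III). This means that for some $b\geq 1$, the sheaf $(S^{ab}\mathcal E)^{**}\otimes H^b$ is generically generated by its global sections. Since $\mathcal E$ is locally free in codimension one, there is an effective divisor $E_1$ as in (b) such that
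$$|ab(mK_{X/Y}-Z)+bf^*H+E_1|$$
has no base points over a dense open subset of $Y$. Let $D_1$ be a general member. Put $c=\frac{m-1}{mab}<1$ and $E=\lceil cE_1\rceil$. Then $(m-1)K_X+E\sim_{\QQ}f^*A+D$, where
$$A=(m-1)\Big(A_0-\frac{H}{ma}\Big),\qquad D=\frac{m-1}{m}Z+cD_1+(E-cE_1)+(m-1)f^*E_0.$$
The divisor $D$ is effective, and $A$ is ample for large $a$.

Let $\pi:X'\rightarrow X$ be a log resolution of $D$. Put $N=\pi^*((m-1)K_X+E)-\lfloor\pi^*D\rfloor$. Then $(f\circ\pi,N,\{\pi^*D\},A)$ is an adjoint datum, and
$$\pi_*(K_{X'}+N)=\mathcal O_X(mK_X+E)\otimes\mathcal J(D),$$
where $\mathcal J(D)$ is the multiplier ideal. By (b), $h^0(K_{X'}+N)\leq P_m(X)$.

Over a dense open subset of $Y$, Bertini's theorem shows that $Z+D_1$ has simple normal crossing support, and that $D_1$ is reduced with no component in common with $Z$. There $\mathcal J(D)=\mathcal O(-\lfloor\frac{m-1}{m}Z\rfloor)\supset\mathcal O(-Z)$. So by (c), $(f\circ\pi)_*(K_{X'}+N)$ has rank $P_m(F)$. Theorem \ref{lower} gives $P_m(X)\geq P_m(F)A^n/n!$. Letting $a\rightarrow\infty$ and then $\epsilon\rightarrow0$ proves the first inequality.

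For $m\geq3$, Corollary \ref{growth} gives $P_{k(m-1)}(Y)\geq k^nP_{m-1}(Y)$. Dividing by $k^n$ and letting $k\rightarrow\infty$, we get $(m-1)^n\vol(Y)/n!\geq P_{m-1}(Y)$. The second inequality follows.
\end{proof}

\section{Examples}\label{eg}

(1) \emph{Equality in Theorem \ref{main}.} Let $S$ be an abelian variety of dimension $d$, and let $L$ be ample on $S$. Let $I:X\rightarrow S$ be the Weierstrass fibration $y^2=x^3+g_4x+g_6$, where $g_i\in H^0(S,iL)$ is general. Then $X$ is smooth by Bertini's theorem, and $K_X=I^*L$. So $P_m(X)=m^d\chi(L)$, and equality holds for all $a,b$.

(2) \emph{The hypotheses of Theorem \ref{main}.} A curve of genus $2$ has $d=1$ and $P_2=3<2P_1$. So the case $a=b=1$ has to be excluded.

Next let $C\rightarrow\mathbb P^1$ be a Galois cover with group $G=(\mathbb Z/2)^2$, branched at five points. Let $G$ act on an elliptic curve $E$ faithfully by translations, and put $X=(C\times E)/G$. Then $\sd(X)=2$ and $S=\mathbb P^1$. The canonical bundle formula gives $P_2(X)=2$ and $P_4(X)=3<2P_2(X)$. So the Shafarevich dimension has to be computed on $S$.

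(3) \emph{The shift in Theorem \ref{fib}.} Let $C$ be a curve of genus $2$ with an involution $\iota$ whose quotient is an elliptic curve $E$. Let $Y$ and $X$ be resolutions of the diagonal quotients $C^2/\iota$ and $C^3/\iota$. The latter is the threefold of Ein and Lazarsfeld \cite{EL}. The surface $Y$ is of general type and generically finite over $E^2$. We may assume that projection induces a fibration $X\rightarrow Y$, with general fiber $F=C$.

Both quotients have canonical singularities, and the quotient maps are \'etale in codimension one. So pluricanonical forms on $X$ and $Y$ are the invariant forms on the products. For $m\geq2$, the space $H^0(C,mK_C)$ has dimension $2m-1$. Since $\iota$ has two fixed points, its trace on this space is $(-1)^m$. Therefore
$$P_m(Y)=\frac{(2m-1)^2+1}{2},\qquad P_m(X)=\frac{(2m-1)^3+(-1)^m}{2}.$$
Thus $P_m(X)<P_m(F)P_m(Y)$ for every $m\geq2$.

\end{document}
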